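\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OA}{\mathcal{OA}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand\Aut{\operatorname{Aut}}
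\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Map{\operatorname{Map}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\id{\operatorname{id}}

\title{The homotopy type of the space of group actions\\ on a Kirchberg algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a countable discrete group, or more generally a second countable Lie group, and let $A$ be a Kirchberg algebra.
We prove that the space of $G$-actions on $A$ is weakly homotopy equivalent to the space of based maps from $BG$ to $B\Aut(A)$.
Thus the classification by bundles over $BG$, conjectured by Izumi for torsion-free amenable groups,
holds for all of these groups, and in families, when actions are compared by homotopy.
As applications, we classify the actions absorbing a model action up to cocycle conjugacy,
realize Borel equivariant higher twists of $K$-theory by equivariant bundles,
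and count homotopy classes of actions on the Cuntz algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper takes up the topological approach to group actions on Kirchberg algebras proposed by Izumi \cite{I10}
and developed by Izumi and Matui \cite{IM}.
An action $\alpha$ of a group $G$ on a $C^*$-algebra $A$ is a continuous homomorphism $G\to\Aut(A)$,
so it induces a based map $B\alpha:BG\to B\Aut(A)$ of classifying spaces.
For homomorphisms between discrete groups, nothing is lost or gained in passing to classifying spaces.
For most topological target groups the two sides are very different.
For instance, a $U(n)$-bundle coming from a representation of a discrete group has torsion Chern classes.
The following theorem, conjectured in \cite{I10,IM}, says that the automorphism group of a Kirchberg algebra is exceptional in this respect.

\begin{theorem}[Izumi--Matui, Meyer, Gabe--Szab\'o]\label{known}
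If $G$ is countable, amenable and torsion-free, and $A$ is a stable Kirchberg algebra, then $\cB:[\alpha]\mapsto[B\alpha]$
is a bijection from the cocycle conjugacy classes of outer $G$-actions on $A$ onto $[BG,B\Aut(A)]$.
\end{theorem}

Izumi and Matui \cite{IM} proved this for poly-$\Z$ groups.
Meyer \cite[Theorem 3.10]{Me21} used the Higson--Kasparov theorem to identify $[BG,B\Aut(A)]$ with the set of $KK^G$-equivalence classes of actions,
and the dynamical Kirchberg--Phillips theorem of Gabe and Szab\'o completed the proof \cite[Theorem 6.6]{GS}.
Both hypotheses on $G$ are needed.
The space $B\Aut(\cO_2\otimes\K)$ is weakly contractible, yet $\Z_2$ has many outer actions on $\cO_2\otimes\K$ \cite{I04},
and a non-amenable group has both amenable and non-amenable ones.
This leaves two questions for a general group: which bundles over $BG$ come from actions, and what does the bundle remember about the action?
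We answer both.

We first fix terminology.
Throughout, $G$ is a second countable Lie group.
Dimension zero is allowed, so \textit{every countable discrete group is included}.
A Kirchberg algebra is either unital or stable. We treat both cases and do not assume the UCT.
An action $\alpha$ is \textit{outer} if $\alpha_g$ is not implemented by a unitary multiplier for any $g\neq1$.
Two actions are \textit{cocycle conjugate} if one is conjugate to a perturbation $g\mapsto\Ad u_g\circ\alpha_g$ of the other
by a strictly continuous cocycle $u:G\to U(M(A))$.
We give $\Aut(A)$ the point-norm topology and $\Hom(G,\Aut(A))$ the compact-open topology,
and we write $\OA(G,A)$ for the subspace of outer actions.
Actions in the same path component of $\Hom(G,\Aut(A))$ are called \textit{homotopic}.
The principal $\Aut(A)$-bundle classified by $B\alpha$ is
$$\cP_\alpha=(EG\times\Aut(A))/G,\qquad g\cdot(z,\theta)=(gz,\alpha_g\circ\theta).$$
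A base point $z_0\in EG$ gives it the base point $[(z_0,\id)]$.

Our main result determines the weak homotopy type of the space of actions.

\begin{theorem}\label{main}
For every second countable Lie group $G$ and every Kirchberg algebra $A$, the map
$$B:\Hom(G,\Aut(A))\ni\alpha\mapsto B\alpha\in\Map_*(BG,B\Aut(A))$$
is a weak homotopy equivalence, and so is its restriction to $\OA(G,A)$.
\end{theorem}

\begin{cor}\label{components}
Let $G$ and $A$ be as above.
\begin{itemize}
\item[$(1)$] Every principal $\Aut(A)$-bundle over $BG$ is isomorphic to $\cP_\alpha$ for some outer action $\alpha$.
\item[$(2)$] Two actions $\alpha$ and $\beta$ are homotopic if and only if there is a base-point-preserving isomorphism $\cP_\alpha\cong\cP_\beta$.
If both are outer, the homotopy can be chosen through outer actions.
\item[$(3)$] Let $\cG_*(\cP_\alpha)$ be the group of base-point-preserving automorphisms of $\cP_\alpha$.
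Then $\pi_k(\cG_*(\cP_\alpha))\cong\pi_{k+1}(\Hom(G,\Aut(A)),\alpha)$ for all $k\geq0$.
\end{itemize}
\end{cor}

Part (1) extends the realization theorems of \cite{IM} and \cite{Me21} to groups with torsion, to groups with property (T), and to unital algebras.
Parts (2) and (3) bear on two points raised in the introduction of \cite{IM}:
the meaning of the unstabilized bundle $\cP_\alpha$ for unital $A$ (see Remark \ref{unital}), and the topology of the gauge group.

Homotopy does not imply cocycle conjugacy in general, and Theorem \ref{main} does not give a new proof of Theorem \ref{known}.
Combined with \cite{GS}, however, it shows that the conclusion of Theorem \ref{known} holds for every $G$ on a suitable class of actions.
Given an action $\delta$, we call $\alpha$ \textit{$\delta$-absorbing} if $\delta\otimes\alpha$ is cocycle conjugate to $\alpha$.

\begin{theorem}\label{cocycle}
Every second countable Lie group $G$ has an action $\delta$ on $\cO_\infty\otimes\K$ with the following properties for every stable Kirchberg algebra $A$.
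\begin{itemize}
\item[$(1)$] For actions $\alpha$ and $\beta$ on $A$, we have $\cP_\alpha\cong\cP_\beta$ if and only if
$\delta\otimes\alpha$ and $\delta\otimes\beta$ are cocycle conjugate.
\item[$(2)$] The map $\cB$ is a bijection from the cocycle conjugacy classes of $\delta$-absorbing actions on $A$ onto $[BG,B\Aut(A)]$.
\end{itemize}
If $G$ is discrete, amenable and torsion-free, the $\delta$-absorbing actions are exactly the outer ones.
\end{theorem}

Our method also applies over a $G$-space.
By an \textit{$A$-bundle} we mean a locally trivial bundle with fiber $A$ and structure group $\Aut(A)$.
An $A$-bundle over a $G$-space $X$ is \textit{equivariant} if $G$ acts continuously on its total space, covering the action on $X$,
by $*$-isomorphisms between the fibers. The local trivializations need not respect the action.
Two equivariant $A$-bundles are \textit{concordant} if they are the two ends of an equivariant $A$-bundle over $X\times[0,1]$.
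We write $X_{hG}=(X\times EG)/G$ for the Borel construction.

\begin{theorem}\label{Borel}
Let $X$ be a finite dimensional compact metrizable $G$-space, and let $A$ be a Kirchberg algebra.
Then the Borel construction is a bijection from the concordance classes of equivariant $A$-bundles over $X$ onto $[X_{hG},B\Aut(A)]$.
\end{theorem}

Here are some examples.
Let $D$ be a strongly self-absorbing Kirchberg algebra.
Dadarlat and Pennig \cite{DP} proved that $\Aut(D)$ is contractible and that $B\Aut(D\otimes\K)$ represents
the first group of a cohomology theory $E_D^*$.
By Theorem \ref{main}, the space $\OA(G,D)$ is weakly contractible, and
$$\pi_k(\OA(G,D\otimes\K))\cong\tilde{E}_D^{1-k}(BG),\qquad k\geq0.$$
By Theorem \ref{Borel}, every class in $E^1_D(X_{hG})$, that is, every Borel equivariant higher twist of $K$-theory,
comes from an equivariant $D\otimes\K$-bundle over $X$.
Evans and Pennig \cite{EP} constructed such bundles over $SU(n)$ for the twists given by exponential functors.
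For the Cuntz algebras we obtain the following.

\begin{theorem}\label{Cuntz}
Let $m\geq2$.
\begin{itemize}
\item[$(1)$] If $BG$ is homotopy equivalent to a finite complex whose integral cohomology has no $m$-torsion,
then $G$ has exactly $|\tilde{K}^0(BG)\otimes\Z_m|$ homotopy classes of actions on $\cO_{m+1}$.
For the fundamental group of a closed orientable surface of positive genus, this number is $m$.
\item[$(2)$] The circle group $\T$ has continuum many homotopy classes of actions on $\cO_{m+1}$.
\end{itemize}
\end{theorem}

We now turn to the method.
Put $I=[0,1]$.
For a closed invariant subset $Y$ of a $G$-space $X$, we call $(X,Y)$ a \textit{$G$-NDR pair} if
there is an equivariant homotopy, fixing $Y$ pointwise, from $\id_X$ to a map that sends an invariant open neighborhood of $Y$ into $Y$.
All the results above rest on the following relative statement.

\begin{theorem}[Strictification Theorem]\label{strict}
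Let $(X,Y)$ be a $G$-NDR pair with $X$ compact, metrizable and finite dimensional, and let $A$ be a Kirchberg algebra.
Let $\cA$ be an equivariant $A$-bundle over $X\times EG$ whose restriction to $Y\times EG$ is $\cC_Y\times EG$
for an equivariant $A$-bundle $\cC_Y$ over $Y$.
Then there are equivariant $A$-bundles $\cC$ over $X$ and $\cF$ over $X\times I\times EG$ such that
\begin{itemize}
\item $\cC$ extends $\cC_Y$, and the stabilizer of each $x\in X\setminus Y$ acts outerly on $\cC_x$,
\item over $X\times\{0\}\times EG$, the bundle $\cF$ is $\cC\times EG$,
\item over $((X\times\{1\})\cup(Y\times I))\times EG$, the bundle $\cF$ is the pullback of $\cA$.
\end{itemize}
The last two identifications agree over $Y\times\{0\}\times EG$.
\end{theorem}

Meyer \cite[Section 3]{Me21} turns a bundle over $BG$ into a $G$-algebra by tensoring it over $EG$ with a proper $G$-algebra,
and we borrow this idea.
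His proper algebra is $KK^G$-equivalent to $\C$, which is where the hypotheses on $G$ enter.
The point of the present paper is that a homotopy of actions requires much less.
If an equivariant embedding of Kirchberg algebras is a $KK$-equivalence \textit{after forgetting the actions},
and is unital in the unital case, then its mapping cylinder is a trivial field by a theorem of Dadarlat \cite{D09}.
It therefore defines a path of actions.
Accordingly, we construct equivariant inclusions
$$\C e\subset W\supset J$$
that are non-equivariant $KK$-equivalences, where $J$ is an ideal of $W$ living over $EG$.
This is a concrete relative of the Kasparov--Skandalis algebra \cite{KS} and of the Dirac morphism of Meyer and Nest \cite{MN},
with free actions in place of proper ones.
Since only inclusions are involved, the twisted and untwisted algebras can be glued into one continuous field, which is what the relative statement needs.
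We make its fibers simple by the Toeplitz algebra construction of Pimsner and Kumjian \cite{Pi,Ku}, in the equivariant form of \cite{BKP,Me21}.

The paper is arranged as follows.
Section 2 lists the tools and deduces Theorems \ref{main} and \ref{Borel} from Theorem \ref{strict}.
Section 3 constructs $W$ and $J$, and Section 4 proves Theorem \ref{strict}.
Section 5 proves Theorem \ref{cocycle}, and is the only place where \cite{GS} is used.
Section 6 treats the Cuntz algebras.

\section{Preliminaries}

All tensor products of $C^*$-algebras are minimal, and $\K=\K(\ell^2)$.
The term $KK$-equivalence, without decoration, ignores group actions.
If $\cD$ is a $C_0(T)$-algebra and $V\subset T$ is closed, $\cD(V)$ denotes the restriction to $V$.
For compact $V$ we write $KK_V$ for Kasparov's $C(V)$-linear theory.
A continuous $C_0(T)$-algebra with nuclear fibers is nuclear.
We identify an equivariant $A$-bundle over a locally compact $G$-space $T$ with its algebra $\Gamma(\cdot)$ of sections vanishing at infinity.
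This is a locally trivial $C_0(T)$-algebra with a continuous $G$-action compatible with the action on $T$.

The analytic input is the following theorem.
Parts (1) and (2) are \cite[Theorems 1.1 and 2.7]{D09}, which rely on Kirchberg's classification theorem \cite{Ki,Ga}.
In the stable case of (2) we also use that a field of stable algebras over $V$ is stable \cite[Proposition 3.4]{HRW}.
Part (3) is due to Blanchard \cite{Bl}; see \cite[Lemma 2.1]{D09} for the reduction to unital algebras.

\begin{theorem}\label{fields}
Let $V$ be a finite dimensional compact metrizable space, and let $\cD$ and $\cD'$ be separable nuclear continuous $C(V)$-algebras.
\begin{itemize}
\item[$(1)$] A $C(V)$-linear homomorphism $\cD\to\cD'$ that is a $KK$-equivalence on each fiber is a $KK_V$-equivalence.
\item[$(2)$] Assume that all fibers of $\cD$ and $\cD'$ are Kirchberg algebras and that $\sigma\in KK_V(\cD,\cD')$ is invertible.
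If all fibers are stable, or if both algebras are unital and $\sigma$ takes $[1]$ to $[1]$, then $\cD\cong\cD'$ as $C(V)$-algebras.
\item[$(3)$] There is a $C(V)$-linear embedding $\cD\subset C(V,\cO_2)$.
\end{itemize}
\end{theorem}

For a $C^*$-correspondence $E$ over $D$, the Toeplitz algebra $\cT(E)$ is generated by $D$ and the creation operators $S_\xi$, $\xi\in E$,
on the Fock module. It is universal for representations of $E$ \cite{Pi}.
The next lemma is essentially due to Kumjian \cite{Ku}. We include the proof of simplicity because our algebras are not unital.

\begin{lemma}\label{Toeplitz}
Let $D\neq0$ be separable and nuclear, and let $\pi$ be a faithful nondegenerate representation of $D$ on a separable Hilbert space $H$.
Let $E=H\otimes\ell^2\otimes D$ with the left action $\pi\otimes1\otimes1$.
Then $\cT(E)$ is separable, nuclear and simple, and $D\subset\cT(E)$ is a $KK$-equivalence.
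\end{lemma}

\begin{proof}
For nuclearity see \cite[Theorem 7.2]{Ka}, and for the $KK$-equivalence see \cite[Theorem 4.4]{Pi}.
Let $\Phi:\cT(E)\to D$ be the compression to the degree zero part of the Fock module.
Fix $\eta\in H$ and $a\in D$, and put $S_j=S_{\eta\otimes\epsilon_j\otimes a}$, where $(\epsilon_j)$ is the standard basis of $\ell^2$.
We have $\|S_j^*S_\xi\|\to0$ for each $\xi\in E$.
Checking on monomials in the generators, we get
$$\lim_{j\to\infty}S_j^*xS_j=\langle\eta,\pi(\Phi(x))\eta\rangle a^*a,\qquad x\in\cT(E).$$
The degree zero part generates the Fock module under $\cT(E)$, so every nonzero closed ideal contains some $x$ with $\Phi(x)\neq0$.
By the formula it contains $D$, and $D$ contains an approximate unit of $\cT(E)$.
\end{proof}

Let $\nu$ be the quasi-free $G$-action on $\cO_\infty$ given by the representation $L^2(G)\otimes\ell^2$,
and let $\mu=\nu^{\otimes\infty}$, acting on $\cO_\infty^{\otimes\infty}\cong\cO_\infty$.

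\begin{lemma}\label{outer}
If $g\neq1$, then $\theta\otimes\mu_g$ is outer for every automorphism $\theta$ of a nonzero $C^*$-algebra $D$.
\end{lemma}

\begin{proof}
Choose $a$ with $\nu_g(a)\neq a$, and let $a_n$ be its copy in the $n$-th tensor factor.
For a unitary multiplier $u$, the sequence $\Ad u(1\otimes a_n)-1\otimes a_n$ tends to $0$ strictly.
But $\|d\otimes(\mu_g(a_n)-a_n)\|$ is a positive constant for $0\neq d\in D$.
\end{proof}

Next we choose models for the classifying spaces.
For a topological group $H$, Milnor's join $E_MH$ consists of the finite formal convex combinations $\sum_{k\geq1}t_kh_k$.
It carries the coarsest topology for which each $t_k$ is continuous and each $h_k$ is continuous on $\{t_k>0\}$.
Its base point is given by $t_1=1$ and $h_1=1$.
We take $B\Aut(A)=E_M\Aut(A)/\Aut(A)$ and denote the universal $A$-bundle by $\cU=(E_M\Aut(A)\times A)/\Aut(A)$.

The space $E_MG/G$ has the homotopy type of a countable CW-complex.
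By \cite[Theorem 1]{Mi}, there is a based homotopy equivalence $BG\to E_MG/G$,
where $BG$ is a countable locally finite simplicial complex with a base vertex $*$.
Let $EG$ be the pullback of $E_MG$, with base point $z_0$ and canonical map $\kappa:EG\to E_MG$.
Then $EG$ is a universal principal $G$-bundle.
It is a second countable locally compact proper $G$-space, and its compact subsets are finite dimensional.
Since $X\times EG\to X_{hG}$ is a principal $G$-bundle,
equivariant $A$-bundles over $X\times EG$ are the same as $A$-bundles over $X_{hG}$.

An action $\alpha$ gives a map $E\alpha:\sum t_kg_k\mapsto\sum t_k\alpha_{g_k}$, and hence a bundle map
\begin{equation}\label{canonical}
(EG\times A)/G\ni[(z,a)]\mapsto[(E\alpha(\kappa(z)),a)]\in\cU
\end{equation}
covering $B\alpha$.
It is jointly continuous in $\alpha$ and $[(z,a)]$. In particular, $B$ is continuous.

We use two standard facts about bundles.
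The first is the homotopy lifting extension property \cite[Theorem I.7.16]{W}.
The second holds because bundle maps into $\cU$ are the sections of a bundle with contractible fiber $E_M\Aut(A)$.

\begin{lemma}\label{extension}
\begin{itemize}
\item[$(1)$] Let $(S,S')$ be an NDR pair of metrizable spaces, and let $i\in\{0,1\}$.
Given a fiber bundle over $S\times I$, every section over $(S\times\{i\})\cup(S'\times I)$ extends to $S\times I$.
\item[$(2)$] Given an $A$-bundle over a CW-complex, every bundle map into $\cU$ defined over a subcomplex extends to the whole bundle.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{strict}]
Let $n\geq0$ and $(X,Y)=(D^n,S^{n-1})$, with trivial $G$-action.
Let $\alpha:Y\to\Hom(G,\Aut(A))$ and $\varphi:X\to\Map_*(BG,B\Aut(A))$ be continuous with $\varphi|_Y=B\circ\alpha$.
We will extend $\alpha$ to a continuous map $\tilde{\alpha}$ on $X$, with outer values on $X\setminus Y$,
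such that $B\circ\tilde{\alpha}$ is homotopic to $\varphi$ relative to $Y$.
This proves both assertions.
Indeed, $n=0$ gives surjectivity on $\pi_0$, constant $\alpha$ gives surjectivity on $\pi_n$, and general $\alpha$ gives injectivity on $\pi_{n-1}$.

Regard $\varphi$ as a map on $X\times BG$, and let $\cA$ be the pullback of $\varphi^*\cU$ to $X\times EG$.
By (\ref{canonical}), its restriction to $Y\times EG$ is $\cC_Y\times EG$, where $\cC_Y=Y\times A$ carries the action $\alpha$.
Since $\varphi$ consists of based maps, $\cA$ is trivialized over $X\times\{z_0\}$, compatibly with $\cC_Y$.
Take $\cC$ and $\cF$ from Theorem \ref{strict}, and put $Z=X\times I$ and $Z_1=(X\times\{1\})\cup(Y\times I)$.
By Lemma \ref{extension}(1), the trivialization of $\cF$ over $Z_1\times\{z_0\}$ extends over $Z\times\{z_0\}$.
This identifies $\cC$ with $X\times A$, and the action on $\cC$ becomes a continuous extension $\tilde{\alpha}$ of $\alpha$ that is outer off $Y$.

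Now consider the $A$-bundle $\cF/G$ over $Z\times BG$.
We map it into $\cU$ over $X\times\{0\}\times BG$ by (\ref{canonical}) applied to $\tilde{\alpha}$,
over $Z_1\times BG$ by the canonical map $\varphi^*\cU\to\cU$,
and over $Z\times\{*\}$ by the trivialization.
These maps agree on the overlaps, so they extend over $Z\times BG$ by Lemma \ref{extension}(2).
The underlying map $X\times I\times BG\to B\Aut(A)$ is the required homotopy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{components}]
The path components of $\Map_*(BG,B\Aut(A))$ correspond to the isomorphism classes of based principal bundles, which gives (1) and (2).
The component of $B\alpha$ is weakly equivalent to the classifying space of $\cG_*(\cP_\alpha)$ (see \cite{Go}), which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Borel} assuming Theorem \ref{strict}]
The space $X_{hG}$ is paracompact, so the two ends of an $A$-bundle over $X_{hG}\times I$ are isomorphic.
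Hence the map is well defined, and Theorem \ref{strict} with $Y=\emptyset$ shows that it is surjective.
Suppose that $\cC_0\times EG$ and $\cC_1\times EG$ are equivariantly isomorphic.
Use the isomorphism to identify the end at $1$ of $\cA=\cC_0\times I\times EG$ with $\cC_1\times EG$.
Theorem \ref{strict} for the pair $(X\times I,X\times\partial I)$ then gives a concordance from $\cC_0$ to $\cC_1$.
\end{proof}

\section{A free model of the complex numbers}

The aim of this section is the following theorem.

\begin{theorem}\label{model}
There are a separable nuclear $C^*$-algebra $W$ with a $G$-action $\omega$, an invariant closed ideal $J$ of $W$,
an invariant projection $e\in W$, and an equivariant continuous map $f:\Prim J\to EG$,
such that $W/J$ is $KK$-contractible and the inclusions $\C e\subset W$ and $J\subset W$ are $KK$-equivalences.
\end{theorem}

We first kill the class of an invariant projection by attaching a free $G$-space.

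\begin{lemma}\label{index}
There are a unitary representation of $G$ on a separable Hilbert space $H$, an invariant rank one projection $e_1\in\K(H)$,
and an equivariant extension of separable $G$-$C^*$-algebras
$$0\to\K(H)\to N\xrightarrow{\ \sigma\ }C_0(\Sigma)\to0,$$
such that $[e_1]=0$ in $K_0(N)$ and $\Sigma$ admits an equivariant continuous map $\tau:\Sigma\to G$.
\end{lemma}

\begin{proof}
Let $G$ act on the manifold $M=G\times\R$ by left translation in the first variable, and fix an invariant Riemannian metric.
Let $\Psi\subset B(L^2(M))$ be the norm closure of the classical pseudodifferential operators of order zero with compactly supported kernels.
Conjugation defines a continuous $G$-action on $\Psi$.
The principal symbol is an equivariant surjection $\Psi\to C_0(\Sigma)$ with kernel $\K(L^2(M))$, where $\Sigma$ is the cosphere bundle of $M$.
The index map $K_1(C_0(\Sigma))\to\Z$ is onto.
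Indeed, $\dim M\geq1$, so the Bott element of a coordinate chart is represented by an invertible matrix symbol
equal to $1$ outside a compact set, and its index is $\pm1$ \cite{AS}.

Let $H=L^2(M)\oplus\C$, where $G$ acts trivially and $\Psi$ acts as zero on $\C$.
Put $N=\K(H)+\Psi$, and let $e_1$ be the projection onto $\C$.
The index map of $N$ is still onto, so $[e_1]=0$ in $K_0(N)$.
For $\tau$ we take the projection $\Sigma\to M\to G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let
$$W_1=\{(n,\phi)\in N\oplus C_0([0,1)\times\Sigma);\;\phi(0,\cdot)=\sigma(n)\}.$$
The ideal $\K(H)$ of $W_1$ has the contractible quotient $C_0([0,1)\times\Sigma)$, so $\C e_1\subset W_1$ is a $KK$-equivalence.
The ideal $J_1=C_0((0,1)\times\Sigma)$ has quotient $N$.
Using the injective equivariant connecting maps $x\mapsto x\otimes e_1$, we put
$$W=\varinjlim W_1^{\otimes n},\qquad N_\infty=\varinjlim N^{\otimes n},\qquad J=\ker(W\to N_\infty),$$
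and we let $e\in W$ be the image of $e_1$.
Both $W$ and $N_\infty$ are inductive limits of separable type I algebras, so they are nuclear and satisfy the UCT.
By continuity of $K$-theory, $K_0(W)=\Z[e]\cong\Z$ and $K_1(W)=0$.
The connecting maps for $N_\infty$ act on $K$-theory as the product with $[e_1]=0$, so $K_*(N_\infty)=0$.
Hence $\C e\subset W$ is a $KK$-equivalence and $W/J=N_\infty$ is $KK$-contractible.
The extension is semisplit, so $J\subset W$ is a $KK$-equivalence too.

It remains to define $f$.
Multiplication by the coordinate $t\in[0,1)$ gives an invariant central multiplier $(n,\phi)\mapsto(0,t\phi)$ of $W_1$ that annihilates $e_1$.
We view it as a continuous function $t$ on $\Prim W_1$.
The open set $\{t>0\}$ is $\Prim J_1=(0,1)\times\Sigma$, and $\tau$ is defined on it.
Splitting off the $k$-th tensor factor of $W$ gives an equivariant continuous map $\Prim W\ni\fp\mapsto\fp_k\in\Prim W_1$.
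Put $t_k(\fp)=t(\fp_k)$, and put $g_k(\fp)=\tau(\fp_k)$ when $t_k(\fp)>0$.

The open sets $\{\fp;\;W_1^{\otimes n}\not\subset\fp\}$ cover $\Prim W$, and on the $n$-th one $t_k$ vanishes for all $k>n$.
Thus the sum $\sum_kt_k$ is locally finite.
The kernel of $W_1^{\otimes n}\to N^{\otimes n}$ is the sum of the $n$ ideals obtained by replacing one factor $W_1$ with $J_1$.
It follows that $\Prim J=\{\sum_kt_k>0\}$, and
$$\Prim J\ni\fp\mapsto\sum_k\frac{t_k(\fp)}{\sum_jt_j(\fp)}\,g_k(\fp)\in E_MG$$
is continuous and equivariant.
We obtain $f$ by composing it with an equivariant map $E_MG\to EG$.
\end{proof}

\section{Proof of Theorem \ref{strict}}

In Steps I and II we keep the notation of Theorems \ref{strict} and \ref{model}.
We speak of the unital case or the stable case according to the type of $A$.

\subsection{Step I}

We construct two actions that agree except over a closed subset of $X\times I$.

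Let $\cA_0$ be the restriction of $\cA$ to $X\times\{z_0\}$, with fibers $A_x$.
Let $k_t:EG\to EG$ be a homotopy from the constant map $z_0$ to the identity.
Consider the bundle over $X\times EG\times I$ whose fiber at $(x,z,t)$ is the space of isomorphisms from $A_x$ to $\cA_{(x,k_t(z))}$.
The identity is a section where $t=0$ or $x\in Y$, and it extends by Lemma \ref{extension}(1).
Thus we may identify $\cA$ with $\cA_0\times EG$, non-equivariantly, without changing the given identification over $Y\times EG$.
The action on $\cA$ is then given by isomorphisms
$$c(g,x,z):A_x\to A_{gx},$$
which do not depend on $z$ when $x\in Y$.

Put $Z=X\times I$.
Reversing and reparametrizing the homotopy of the $G$-NDR pair, we get an invariant open set $U\supset Y$ and an equivariant map $R:Z\to X$ with
$$R(x,1)=x,\qquad R(y,s)=y\quad(y\in Y),\qquad R(U\times[0,\tfrac12])\subset Y.$$
The sets
$$Z_0=(X\setminus U)\times[0,\tfrac12],\qquad Z_1=(X\times\{1\})\cup(Y\times I)$$
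are closed, invariant and disjoint.
By universality, the two projections $EG\times EG\to EG$ are equivariantly homotopic.
So there is an equivariant map $h:EG\times EG\times I\to EG$ with
$$h(z',z,0)=z',\qquad h(z',z,s)=z\quad(s\geq\tfrac12).$$

We put $T=Z\times EG$ and write its points as $w=(\zeta,z)$ with $\zeta=(x,s)$.
We abbreviate $A_\zeta=A_{R(\zeta)}$ and $c(g,\zeta,z)=c(g,R(\zeta),z)$.
Let $\Lambda=\Gamma(R^*\cA_0)$, so that $C_0(EG)\otimes\Lambda$ is the section algebra of the equivariant bundle $(R\times\id)^*\cA$ over $T$.
Set
$$\cM=W\otimes C_0(EG)\otimes\Lambda,\qquad\cM_J=J\otimes C_0(EG)\otimes\Lambda.$$
These are locally trivial $C_0(T)$-algebras with fibers $W\otimes A_\zeta$ and $J\otimes A_\zeta$.
Our first action is the tensor product action $\gamma^1$ on $\cM$. On the fiber at $w$ it is $\omega_g\otimes c(g,\zeta,z)$.

An element $d\in\cM_J$ is determined by its values $d(\fp,w)\in(J/\fp)\otimes A_\zeta$ for $\fp\in\Prim J$ and $w\in T$.
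Define an equivariant continuous map
$$F:\Prim J\times T\to EG,\qquad F(\fp,w)=h(f(\fp),z,s).$$

\begin{lemma}\label{twist}
There is a continuous action $\gamma^0$ on $\cM_J$ such that
\begin{equation}\label{formula}
(\gamma^0_gd)(g\fp,gw)=\bigl(\omega_g\otimes c(g,\zeta,F(\fp,w))\bigr)(d(\fp,w)).
\end{equation}
If $\zeta\notin Z_0$, then $\gamma^0_g$ and $\gamma^1_g$ agree on the fiber $J\otimes A_\zeta$ at $w$.
\end{lemma}

\begin{proof}
We have $\Prim(J\otimes C_0(T))=\Prim J\times T$.
By the Dauns--Hofmann theorem, $\phi\mapsto\phi\circ F$ is a nondegenerate action of $C_0(EG)$ on $J\otimes C_0(T)$ by central multipliers.
Hence there is a surjective homomorphism
$$m:(J\otimes C_0(T))\otimes(C_0(EG)\otimes\Lambda)\to\cM_J$$
with $m(b\otimes\phi\otimes a)(\fp,w)=\phi(F(\fp,w))\,b(\fp,w)\otimes a(\zeta)$.
An element $y$ of the domain has values $y(\fp,w,z',\zeta')\in(J/\fp)\otimes A_{\zeta'}$, and
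$$m(y)(\fp,w)=y(\fp,w,F(\fp,w),\zeta).$$
As $F$ is equivariant, $\ker m$ is invariant under the tensor product action on the domain.
The induced action on the quotient $\cM_J$ is continuous and satisfies (\ref{formula}).

Let $\zeta\notin Z_0$.
If $s>1/2$, then $F(\fp,w)=z$.
Otherwise $x\in U$, so $R(\zeta)\in Y$ and $c(g,\zeta,\cdot)$ is constant.
In both cases $c(g,\zeta,F(\fp,w))=c(g,\zeta,z)$.
\end{proof}

\subsection{Step II}

We glue the two actions.
Put $B_\zeta=J\otimes A_\zeta$ in the stable case, and $B_\zeta=J\otimes A_\zeta+W\otimes1$ in the unital case.
Define
$$D_w=\begin{cases}
B_\zeta,&\zeta\in Z_0,\\
e\otimes A_\zeta,&\zeta\in Z_1,\\
W\otimes A_\zeta,&\text{otherwise},
\end{cases}
\qquad
\cD=\{d\in\cM;\;d(w)\in D_w\text{ for all }w\in T\}.$$
Since $Z_0$ and $Z_1$ are closed and disjoint, evaluation at $w$ maps $\cD$ onto $D_w$.
So $\cD$ is a separable continuous $C_0(T)$-algebra with the nuclear fibers $D_w$.
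In the unital case, $e\otimes1\in D_w$ for every $w$.

\begin{lemma}\label{glue}
\begin{itemize}
\item[$(1)$] Each inclusion $D_w\subset W\otimes A_\zeta$ is a $KK$-equivalence.
\item[$(2)$] There is a continuous action $\gamma$ on $\cD$, compatible with the action on $T$, that agrees with $\gamma^1$ over $Z_1\times EG$.
In the unital case it preserves the section $e\otimes1$.
\item[$(3)$] For $s=0$, neither $D_w$ nor the maps $\gamma_g:D_w\to D_{gw}$ depend on $z$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{model}, the inclusions of $e\otimes A_\zeta$ and $J\otimes A_\zeta$ in $W\otimes A_\zeta$ are $KK$-equivalences.
In the unital case $B_\zeta/(J\otimes A_\zeta)\cong W/J$ is $KK$-contractible.
So $J\otimes A_\zeta\subset B_\zeta$ is a $KK$-equivalence, and therefore so is $B_\zeta\subset W\otimes A_\zeta$.

(2) We first define isomorphisms $\gamma_g:D_w\to D_{gw}$.
For $\zeta\notin Z_0$ we use $\gamma^1_g$.
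For $\zeta\in Z_0$ we use $\gamma^0_g$, extended in the unital case by
$$\gamma_g(b+v\otimes1)=\gamma^0_g(b)+\omega_g(v)\otimes1,\qquad b\in J\otimes A_\zeta,\ v\in W.$$
This is a well defined homomorphism, because (\ref{formula}) shows that $\gamma^0_g$ equals $\omega_g\otimes1$ on $J\otimes1$ and that
$\gamma^0_g((v\otimes1)b)=(\omega_g(v)\otimes1)\gamma_g^0(b)$.

Consider the following $C_0(T)$-submodules of $\cD$:
the intersection $\cD\cap\cM_J$;
the elements vanishing over $Z_0\times EG$;
and, in the unital case, the elements with all values in $W\otimes1$.
Their sum maps onto every fiber, so it is dense in $\cD$ by a partition of unity argument.
By Lemma \ref{twist}, the fiber maps $\gamma_g$ induce $\gamma^0_g$ on the first submodule and $\gamma^1_g$ on the other two.
Hence they preserve each submodule and act continuously on it.
Being isometric, they define a continuous action on $\cD$.

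(3) For $s=0$ we have $F(\fp,w)=f(\fp)$, which settles the case $\zeta\in Z_0$.
If $\zeta=(x,0)\notin Z_0$, then $R(\zeta)\in Y$, and $c(g,\zeta,z)$ does not depend on $z$.
\end{proof}

\subsection{Step III}

It remains to replace the fibers by Kirchberg algebras.
We state this step for general $T$ and $\cD$, since it is needed again in Section 5.

\begin{prop}\label{simple}
Let $T$ be a second countable locally compact $G$-space whose compact subsets are finite dimensional, and let $T_1\subset T$ be closed and invariant.
Let $Q$ be a separable $C^*$-algebra, and let $\cD\subset C_0(T,Q)$ be a $C_0(T)$-subalgebra with nonzero nuclear fibers $D_w$
and a continuous action $\gamma$ compatible with the action on $T$.
Let $A$ be a Kirchberg algebra, and assume the following.
\begin{itemize}
\item[$(\mathrm{a})$] $D_w\cong A$ for $w\in T_1$.
\item[$(\mathrm{b})$] Each point of $T$ has a compact neighborhood $V$ with an invertible element $\sigma_V\in KK_V(\cD(V),C(V,A))$.
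\item[$(\mathrm{c})$] If $A$ is unital, there is an invariant continuous section of nonzero projections $p(w)\in D_w$,
equal to the unit of $D_w$ for $w\in T_1$, such that each $\sigma_V$ takes $[p|_V]$ to $[1]$.
\end{itemize}
Then $\cD(T_1)$ extends to an equivariant $A$-bundle $\cF$ over $T$, and the stabilizer of each $w\notin T_1$ acts outerly on $\cF_w$.
If the data $\cD\subset C_0(T,Q)$, $\gamma$, $T_1$ and $p$ are pulled back from a $G$-space $S$
over a closed invariant subset $S\times EG$ of $T$, then so is $\cF$.
\end{prop}

\begin{proof}
Fix a faithful representation $\rho$ of $Q$ on a separable Hilbert space $H_0$.
Let $H=L^2(G,H_0)$, with the left regular representation $\lambda$.
Define a representation $\pi_w$ of $D_w$ on $H$ by
$$(\pi_w(d)\eta)(g)=\rho(\gamma_{g^{-1}}(d))\eta(g),$$
where $\gamma_{g^{-1}}(d)\in D_{g^{-1}w}\subset Q$.
For $d\in\cD$, the element $\gamma_{g^{-1}}(d(w))=(\gamma_{g^{-1}}d)(g^{-1}w)$ of $Q$ is norm continuous in $(g,w)$.
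Hence each $\pi_w$ is faithful, and $w\mapsto\pi_w(d(w))$ is bounded and $*$-strongly continuous.
Moreover,
$$\pi_{gw}(\gamma_g(d))=\lambda_g\pi_w(d)\lambda_g^*,\qquad d\in D_w.$$

The family $(\pi_w)_w$ therefore defines a left action of $\cD$ on the Hilbert $\cD$-module $H\otimes\ell^2\otimes\cD$,
covariant for the continuous action $\lambda\otimes1\otimes\gamma$.
Let $\cE$ be the closed linear span of $\cD\cdot(H\otimes\ell^2\otimes\cD)$.
This is an equivariant correspondence on which the left and right actions of $C_0(T)$ coincide. Its fibers are
$$E_w=\overline{\pi_w(D_w)H}\otimes\ell^2\otimes D_w.$$
Thus $\cT=\cT(\cE)$ is a separable $C_0(T)$-algebra with a continuous compatible $G$-action.

Evaluation at $w$ induces a surjection $\cT/C_0(T\setminus\{w\})\cT\to\cT(E_w)$, and the universal property of $\cT(E_w)$ provides an inverse.
So the fibers of $\cT$ are the algebras $\cT(E_w)$, to which Lemma \ref{Toeplitz} applies.
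For $y\in\cT$, the function $w\mapsto\|y(w)\|$ is upper semicontinuous, as in any $C_0(T)$-algebra.
It is also the supremum of the continuous functions $w\mapsto\|\langle y\xi,y\xi\rangle(w)\|^{1/2}$,
where $\xi$ runs over the unit ball of the Fock module of $\cE$.
Hence $\cT$ is a continuous $C_0(T)$-algebra.

In the stable case, let $L=\cO_\infty\otimes\K$ with the action $\mu\otimes\id$, let $q=1\otimes E_{11}$ with $E_{11}$ a minimal projection,
and put $K_w=\cT(E_w)\otimes L$.
In the unital case, let $L=\cO_\infty$ with the action $\mu$, let $q=1$, and put $K_w=p(w)\cT(E_w)p(w)\otimes L$.
In either case $K_w$ is a Kirchberg algebra.
Define
$$\cF_w=\begin{cases}D_w\otimes q,&w\in T_1,\\K_w,&w\notin T_1,\end{cases}
\qquad\cF=\{y\in\cT\otimes L;\;y(w)\in\cF_w\text{ for all }w\in T\}.$$
This is an invariant continuous $C_0(T)$-subalgebra of $\cT\otimes L$.
Its fibers are the Kirchberg algebras $\cF_w$.
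Over $T_1$ this is seen from the sections $d\otimes q$ in the stable case and $pdp\otimes q$ in the unital case, where $d\in\cD$.
In the stable case all fibers are stable.
In the unital case $\cF(V)$ has the unit $p|_V\otimes1$ for compact $V$.

Let $V$ be as in (b).
The homomorphisms
$$\cD(V)\xrightarrow{\ d\mapsto d\otimes q\ }\cT(V)\otimes L\hookleftarrow\cF(V)$$
are $KK$-equivalences on each fiber, by Lemma \ref{Toeplitz} and because $K_w$ is a full hereditary subalgebra of $\cT(E_w)\otimes L$.
By Theorem \ref{fields}(1) and (b), the algebra $\cF(V)$ is $KK_V$-equivalent to $C(V,A)$.
In the unital case the equivalence preserves the class of the unit by (c).
Theorem \ref{fields}(2) gives $\cF(V)\cong C(V,A)$.
Hence $\cF$ is an equivariant $A$-bundle, and $\cF(T_1)=\cD(T_1)\otimes q$.

An element $g$ fixing $w\notin T_1$ acts on $K_w$ by an automorphism having $\mu_g$ as a tensor factor, so Lemma \ref{outer} gives outerness.
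Finally, suppose that the data are pulled back from $S$ over $S\times EG$.
Then $\pi_w$ does not depend on the $EG$-coordinate there.
So the restrictions of $\cE$, $\cT$ and $\cF$ to $S\times EG$ are, equivariantly,
the tensor products of $C_0(EG)$ with the objects obtained by the same construction over $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
We apply Proposition \ref{simple} to $(\cD,\gamma)$ from Step II, with $T_1=Z_1\times EG$, and with $p=e\otimes1$ in the unital case.
Theorem \ref{fields}(3) gives $\Lambda\subset C(Z,\cO_2)$, and hence an embedding $\cD\subset C_0(T,W\otimes\cO_2)$ that does not depend on $z$.
Condition (a) is clear.
Let $V$ be a compact neighborhood in $T$ over which the bundle $(A_\zeta)$ is trivial.
The homomorphisms
$$\cD(V)\hookrightarrow\cM(V)\xleftarrow{\ a\mapsto e\otimes a\ }C(V,A)$$
are $KK_V$-equivalences by Lemma \ref{glue}(1), Theorem \ref{model} and Theorem \ref{fields}(1).
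In the unital case they send $p|_V$ and $1$ to the same projection.
This verifies (b) and (c), and we obtain an equivariant $A$-bundle $\cF$ over $T$.

On $Z_1$ the map $R$ is the projection to $X$, and $\gamma=\gamma^1$ there.
So $\cF$ restricts over $Z_1\times EG$ to the pullback of $\cA$.
By Lemma \ref{glue}(3) and the last assertion of Proposition \ref{simple},
it restricts over $X\times\{0\}\times EG$ to $\cC\times EG$ for an equivariant $A$-bundle $\cC$ over $X$.
The identification $\cA=\cA_0\times EG$ was the given one over $Y\times EG$, so $\cC$ extends $\cC_Y$ and the two descriptions of $\cF$ agree there.
If $x\notin Y$, then $(x,0)\notin Z_1$.
The fiber $\cC_x$ is then of the form $K_w$, and any $g$ fixing $x$ acts on it by an automorphism having $\mu_g$ as a tensor factor.
This automorphism is outer for $g\neq1$ by Lemma \ref{outer}.
\end{proof}

\section{Cocycle conjugacy}

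We refer to \cite{GS} for the notions of amenable and isometrically shift-absorbing actions.
Both properties pass from an action to its tensor product with any other action on a separable $C^*$-algebra.
For discrete groups acting on Kirchberg algebras, the second is equivalent to outerness.
We use \cite[Theorems D and F]{GS} in the following form.

\begin{theorem}[Gabe--Szab\'o]\label{GS}
\begin{itemize}
\item[$(1)$] Every amenable action on a separable nuclear $C^*$-algebra embeds equivariantly, by a $KK^G$-equivalence,
into an amenable isometrically shift-absorbing action on a stable Kirchberg algebra.
\item[$(2)$] Two amenable isometrically shift-absorbing actions on stable Kirchberg algebras are cocycle conjugate if they are $KK^G$-equivalent.
\end{itemize}
\end{theorem}

The map $f$ of Theorem \ref{model} makes $J$ an equivariant $C_0(EG)$-algebra.
So the action on $J$ is proper, and hence amenable.
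Let $J\subset O$ be an embedding as in Theorem \ref{GS}(1), and let $\delta$ be the action on $O$.
Since $O$ is $KK$-equivalent to $\C$, the Kirchberg--Phillips theorem gives $O\cong\cO_\infty\otimes\K$.
For a stable Kirchberg algebra $A$, we regard $\delta\otimes\alpha$ as an action on $A$ through any isomorphism $O\otimes A\cong A$.

\begin{lemma}\label{absorb}
For every action $\alpha$ on a stable Kirchberg algebra $A$, we have $\cP_{\delta\otimes\alpha}\cong\cP_\alpha$.
\end{lemma}

\begin{proof}
Let $T=[0,2]$ with the trivial action, and let $T_1=\{0,2\}$.
Let $\cD$ consist of the pairs
$$(d,d')\in C([0,1],W\otimes A)\oplus C([1,2],O\otimes A)$$
with $d(0)\in e\otimes A$ and $d(1)=d'(1)\in J\otimes A$.
It is a nuclear continuous $C(T)$-algebra, on which $G$ acts by $\omega\otimes\alpha$ and $\delta\otimes\alpha$.
It embeds in $C(T,\cO_2)$ by Theorem \ref{fields}(3).
For compact $V\subset[0,1)$, the algebra $\cD(V)$ contains $C(V,e\otimes A)$, and for compact $V\subset(0,2]$ it contains $C(V,J\otimes A)$.
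These inclusions are fiberwise $KK$-equivalences, and $J\otimes A$ is $KK$-equivalent to $A$.
So condition (b) holds by Theorem \ref{fields}(1), and Proposition \ref{simple} gives an equivariant $A$-bundle over $[0,2]$
with ends $\alpha$ and $\delta\otimes\alpha$.
Its Borel construction is a bundle over $[0,2]\times BG$, whose two ends are isomorphic.
\end{proof}

The next lemma is standard (compare \cite[Section 2]{IM}).

\begin{lemma}\label{invariance}
Cocycle conjugate actions on a stable Kirchberg algebra $A$ have isomorphic bundles.
\end{lemma}

\begin{proof}
It suffices to treat $\beta_g=\Ad u_g\circ\alpha_g$.
Let $G$ act on $U(M(A))$ by $g\cdot v=u_g\alpha_g(v)$.
This space is contractible in the strict topology \cite[Lemma 4.72]{RW}, so the associated bundle over $BG$ has a section.
That is, there is a continuous map $v:EG\to U(M(A))$ with $v(gz)=u_g\alpha_g(v(z))$.
Then $\Ad v(gz)\circ\alpha_g=\beta_g\circ\Ad v(z)$, and $[(z,\theta)]\mapsto[(z,\Ad v(z)\circ\theta)]$ is an isomorphism $\cP_\alpha\to\cP_\beta$.
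\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
(1) Suppose $\cP_\alpha\cong\cP_\beta$.
Then $C_0(EG)\otimes(A,\alpha)$ and $C_0(EG)\otimes(A,\beta)$ are equivariantly isomorphic as $C_0(EG)$-algebras.
Tensoring with $J$ over $C_0(EG)$, we see that $\omega\otimes\alpha$ and $\omega\otimes\beta$ are conjugate on $J\otimes A$.
Hence $\delta\otimes\alpha$ and $\delta\otimes\beta$ are $KK^G$-equivalent, and so cocycle conjugate by Theorem \ref{GS}(2).
The converse follows from Lemmas \ref{absorb} and \ref{invariance}.

(2) The map is well defined by Lemma \ref{invariance} and injective by (1).
By Corollary \ref{components}(1) and Lemma \ref{absorb}, every bundle is isomorphic to some $\cP_{\delta\otimes\alpha}$.
Applying (1) to the pair $\delta\otimes\alpha$ and $\alpha$ shows that $\delta\otimes\alpha$ is $\delta$-absorbing.
Thus the map is surjective.

Finally, let $G$ be discrete, amenable and torsion-free.
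Every $\delta\otimes\alpha$ is outer, and hence so is every $\delta$-absorbing action.
Conversely, an outer action is $\delta$-absorbing by Lemma \ref{absorb} and Theorem \ref{known}.
\end{proof}

\begin{remark}\label{unital}
Izumi and Matui ask whether the stabilized bundle in their classification for unital algebras can be replaced by $\cP_\alpha$.
Corollary \ref{components} shows that what $\cP_\alpha$ classifies is homotopy, and Lemma \ref{invariance} fails for unital algebras.
Take $G=\Z$ and a unital Kirchberg algebra $A$ with $[1]=0$ in $K_0(A)$ and a unitary $v$ with $[v]\neq0$ in $K_1(A)$.
The automorphisms $\id\otimes\mu_1$ and $\Ad v\otimes\mu_1$ of $A\otimes\cO_\infty$ generate outer actions that differ by a cocycle.
Since $\Aut(\cO_\infty)$ is path connected, their bundles are those of $\id$ and $\Ad v\otimes\id$.
The unit of the first mapping torus has trivial class in $K_0$.
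The second mapping torus is the full corner of $M_2(C(\T,A\otimes\cO_\infty))$ given by the Bott projection of $v\otimes1$, so its unit has nonzero class.
Hence the two bundles are not isomorphic.
\end{remark}

\section{The Cuntz algebra case}

Put $B_m=B\Aut(\cO_{m+1})$.
The first statement below is due to Dadarlat \cite{D07}.
The second is \cite[Theorem 1.6]{D12}, as sharpened in \cite[Theorem 4.12]{IS}.

\begin{theorem}\label{count}
The group $\pi_k(B_m)$ is $\Z_m$ for even $k\geq2$ and is trivial for odd $k$.
If $X$ is a finite connected complex whose integral cohomology has no $m$-torsion, then $|[X,B_m]|=|\tilde{K}^0(X)\otimes\Z_m|$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Cuntz}]
Since $B_m$ is simply connected, based and free homotopy classes of maps into it coincide.
By Theorem \ref{main}, the homotopy classes of $G$-actions on $\cO_{m+1}$ correspond bijectively to $[BG,B_m]$.
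Now (1) follows from Theorem \ref{count}.
A closed orientable surface of positive genus is aspherical, has torsion-free cohomology, and has $\tilde{K}^0\cong\Z$.

For (2), we have $B\T\simeq\C P^\infty$, and $[\C P^n,B_m]$ has $m^n$ elements.
Every map $\C P^n\to B_m$ extends to $\C P^{n+1}$ because $\pi_{2n+1}(B_m)=0$.
There are at most $m$ extensions up to homotopy because $\pi_{2n+2}(B_m)=\Z_m$.
Comparing cardinalities, we see that each class has exactly $m$ extensions.
Thus $\varprojlim[\C P^n,B_m]$ has the cardinality of the continuum, and $[\C P^\infty,B_m]$ maps onto it by the homotopy extension property.
By separability there are at most continuum many actions, which finishes the proof.
\end{proof}

\begin{remark}
The quasi-free actions of $\T$ on $\cO_{m+1}$ fall into countably many homotopy classes,
because $\T$ has only countably many unitary representations of dimension $m+1$ up to equivalence.
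So for $m\geq2$, all but countably many homotopy classes of circle actions on $\cO_{m+1}$ contain no quasi-free action.
On $\cO_2$ and on $\cO_\infty$ there is a single homotopy class.
\end{remark}

\end{document}
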